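# Splice type singularities as universal abelian covers, without the congruence condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Neumann and Wahl proved that splice diagram equations describe the universal abelian cover of a rational homology sphere singularity link, assuming a semigroup condition and a congruence condition. We identify the link without the congruence condition, proving a conjecture stated by Wahl. We also weaken the semigroup condition and compute the resolution graph in closed form. Finally, we construct holomorphic complete intersection universal abelian covers for infinitely many graphs that violate the semigroup condition, and we answer a question of Wahl by showing that this condition cannot simply be deleted.

## 1. Introduction

Let $\Gamma$ be a negative definite tree of rational curves $E_j$, with intersection matrix $A$ and link $\Sigma(\Gamma)$. The group $D=D(\Gamma)=H_1(\Sigma(\Gamma))$ has order $\det\Gamma:=\det(-A)$. Let $W$ be the set of leaves. For $w\in W$, a small curve transverse to $E_w$ defines the *end knot* $K_w\subset\Sigma(\Gamma)$.

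The *splice diagram* $\Delta$ is obtained by suppressing the vertices of valency 2. Its *nodes* are the vertices $v$ of valency $\delta_v\ge3$, and an edge joining two nodes is *inner*. For an edge $e$ at a node $v$, let $\Gamma_{ve}$, $\Delta_{ve}$, $W_{ve}$ be the parts of $\Gamma$, $\Delta$, $W$ lying beyond $v$ in the direction $e$. The weight of $e$ at $v$ is $d_{ve}=\det\Gamma_{ve}$, and $d_v=\prod_e d_{ve}$. Let $\ell_{vw}$ be the product of the weights adjacent to, but not on, the path from $v$ to $w$. Let $H_{ve}$ be the additive monoid generated by the $\ell_{vw}$ with $w\in W_{ve}$.

The *semigroup condition* says that $d_v\in H_{ve}$ for all $v,e$. If $z_w$ is given $v$-weight $\ell_{vw}$, it provides a monomial $M_{ve}$ of weight $d_v$ in the variables of $W_{ve}$. *Splice diagram equations* are
$$\sum_e c_{vie}M_{ve}+(\text{terms of $v$-weight}>d_v)=0,\qquad 1\le i\le\delta_v-2,$$
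where for each node $v$ all maximal minors of $(c_{vie})$ are nonzero. They define a *splice type singularity* $X\subset\mathbb C^W$. The group $D$ acts diagonally on $\mathbb C^W$. The *congruence condition* says that the $M_{ve}$ at each node can be chosen to transform by a single character.

### Previous results

The main theorem of Neumann and Wahl [NW, Theorem 7.2] assumes both conditions, equivariant equations, and that $\Gamma$ is minimal (or quasi-minimal). It states that $D$ acts freely on $X\setminus0$, that $X/D$ has resolution graph $\Gamma$, that $X\to X/D$ is the universal abelian cover, and that $z_w=0$ maps to a curve transverse to $E_w$. The one-node case, where both conditions are vacuous, goes back to Neumann [N2]. **We assume throughout that there are at least two nodes.**

Okuma [O] showed that rational singularities, and minimally elliptic ones with rational homology sphere link, arise as such quotients. The End Curve Theorem [NW10] characterizes these quotients by the existence of functions cutting out the end knots.

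Pedersen proved that $\Delta$ determines the universal abelian cover [P1], as announced in [NW02], and gave an algorithm to construct it [P2]. In [P3] he introduced an orbifold congruence condition and used it to treat two-node diagrams under the semigroup condition alone. The general statement is Conjecture 5.2 of Wahl's survey [W]. Cueto, Popescu-Pampu and Stepanov [CPS] proved that splice type singularities are Newton nondegenerate and computed their local tropicalizations.

### New results

Say that $\Delta$ satisfies the **weak semigroup condition** if, for every node $v$ and inner edge $e$ at $v$, one of the following holds:

- $d_v\in H_{ve}$; or
- all other edges at $v$ end in leaves, and $d_v-\ell_{vw}\in H_{ve}$ for all but at most one of these leaves $w$.

This is strictly weaker than the semigroup condition (Example 6.2). In §3 we define *nondegenerate systems*, a class of equations containing all splice diagram equations.

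**Theorem A.** *Let $\Gamma$ be a negative definite tree with splice diagram $\Delta$.*

1. *Suppose $\Delta$ satisfies the semigroup condition, and let $X$ be defined by any splice diagram equations. Then the link of $X$ is orientation-preservingly diffeomorphic to the universal abelian cover of $\Sigma(\Gamma)$. The diffeomorphism takes $\{z_w=0\}$ to the preimage of $K_w$ for every $w$.*
2. *Every nondegenerate system defines an isolated complete intersection singularity whose oriented link is the universal abelian cover of $\Sigma(\Gamma)$. Such a system exists if and only if $\Delta$ satisfies the weak semigroup condition.*

Part (1) proves Wahl's conjecture. It gives a smooth free action of $D$ on the link, and this cannot be made holomorphic in general. Indeed, if the covering came from a holomorphic map taking each curve $z_w=0$ to a curve transverse to $E_w$, the norms of the $z_w$ would cut out the end knots. The End Curve Theorem would then force the congruence condition.

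The proof computes a resolution. In §2 we attach an explicit integer $n_{xf}$ to each node $x$ and edge $f$ at $x$. Write $n(x,*)=n_{xf}$ when $f$ points from $x$ towards the node or edge $*$.

**Theorem B.** *Let $X$ be defined by a nondegenerate system for $\Delta$, or be the universal abelian cover of any singularity with splice diagram $\Delta$. Then $X$ has a partial resolution, with only cyclic quotient singularities, whose dual graph is as follows.*

- *The vertices over a node $v$ are the tuples $(i_x)$, indexed by the nodes $x\neq v$, with $1\le i_x\le n(x,v)$.*
- *The edges over an inner edge $e=uv$ are the tuples $(i_x)$, indexed by all nodes, with $1\le i_x\le n(x,e)$. Their endpoints are obtained by deleting $i_v$ or $i_u$.*

*The genera, singular points and self-intersections are given by (2.1), (M2) and (4.1) below. In particular they depend only on $\Delta$.*

The next result extends the holomorphic statement of Neumann and Wahl to new graphs. We write $(p,q,r;p',q',r')$ for the diagram with two trivalent nodes, leaf weights $p,q$ and $p',q'$, and weights $r,r'$ on the inner edge.

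**Theorem C.** *Let $\Gamma$ be a minimal good resolution tree with a trivalent node of weight $-\beta$ adjacent to two $(-2)$-leaves. Let $\Gamma_0$ be the third branch at this node. Form $\Gamma^\sharp$ by attaching two copies of $\Gamma_0$, in the same way, to one vertex of weight $-(2\beta-2)$. Suppose $\Gamma^\sharp$ satisfies the semigroup and congruence conditions.*

*Then $\Gamma$ is the resolution graph of $X/G$, where $X$ is of splice type and $G$ is a finite linear group acting freely on $X\setminus0$. If $\det\Gamma_0=1$, then $X\to X/G$ is the universal abelian cover.*

*This applies to every minimal $\Gamma$ with diagram $(2,2,1;p,q,s)$, although these violate even the weak semigroup condition.*

Some hypothesis on $\Delta$ is nevertheless needed.

**Theorem D.** *The integral homology sphere with diagram $(2,3,1;2,3,37)$ is not the link of an isolated complete intersection singularity.*

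This answers Question (a) in [W, §3].

## 2. Weights

Put $\ell'_{vw}=\ell_{vw}d_{ve}/d_v$ for $w\in W_{ve}$, and let $g_{ve}$ be the greatest common divisor of these integers. In §§2–5 we use only two properties of $\Delta$, both proved in [NW, §12]:

- $g_{ve}$ divides $d_{ve}$;
- for an inner edge $e=uv$, the *edge determinant* $d_{ve}d_{ue}-(d_v/d_{ve})(d_u/d_{ue})$ is positive.

Let $(\varepsilon_w)$ be the standard basis of $\mathbb Z^W$. Define
$$b_{ve}=\frac{d_{ve}}{g_{ve}},\qquad a_{ve}=\sum_{w\in W_{ve}}\frac{\ell'_{vw}}{g_{ve}}\,\varepsilon_w,\qquad \omega_v=\sum_w\frac{\ell_{vw}}{d_v}\,\varepsilon_w=\sum_e\frac{a_{ve}}{b_{ve}},$$
$$L_v=\operatorname{lcm}_f b_{vf},\qquad L_{ve}=\operatorname{lcm}_{f\ne e}b_{vf},\qquad n_{ve}=\frac{\prod_{f\neq e}b_{vf}}{L_{ve}},\qquad m_v=L_v\omega_v .$$
For fixed $v$, the vectors $a_{ve}$ are primitive and have disjoint supports. Hence $m_v$ is primitive, and $N_v=\bigoplus_e\mathbb Za_{ve}$ is saturated in $\mathbb Z^W$. Define $\gamma_v$ by
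$$2-2\gamma_v=(2-\delta_v)\frac{\prod_e b_{ve}}{L_v}+\sum_e n_{ve}.\tag{2.1}$$

**Lemma 2.1.** *Let $e=uv$ be an inner edge.*

(a) *$a_{ue}=\sum_{f\ne e}(L_{ve}/b_{vf})\,a_{vf}$.*

(b) *$\omega_u=c\,\omega_v+c'a_{ve}$ with $c,c'>0$.*

(c) *For every node $x\in\Delta_{ve}$ we have $\omega_x=c\,\omega_v+\eta$, where $c>0$ and $\eta$ is positive on $W_{ve}$ and zero elsewhere.*

*Proof.* For $w\in W_{ue}$ we have $\ell'_{uw}=(d_v/d_{ve})\,\omega_{v,w}$. The right side of (a) is primitive. This gives (a), and also $g_{ue}L_{ve}=d_v/d_{ve}$. Therefore
$$\omega_v=\frac{a_{ve}}{b_{ve}}+\frac{a_{ue}}{L_{ve}},\qquad \omega_u=\frac{a_{ve}}{L_{ue}}+\frac{a_{ue}}{b_{ue}}.$$
Positivity of the edge determinant becomes $b_{ve}b_{ue}>L_{ve}L_{ue}$, which gives (b). Iterating (b) along the path from $v$ to $x$ gives (c). ∎

For an inner edge $e=uv$, let $\tau_e$ be the cone $\langle\omega_v,\omega_u\rangle$. For an edge $e=vw$ ending in a leaf, let $\tau_e=\langle\omega_v,\varepsilon_w\rangle$. These are the cones found in [CPS]. Put $N_e=\mathbb Z^W\cap\operatorname{span}\tau_e$, and let $S_e$ be the affine toric surface defined by $\tau_e$ and $N_e$.

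The plane of $\tau_e$ is spanned by $\omega_v$ and $a_{ve}$, so $N_e\subset N_v$. For inner $e$ we have $N_e=\mathbb Za_{ve}\oplus\mathbb Za_{ue}$.

## 3. Nondegenerate systems

A *system* assigns to each node $v$ a tuple $F_v$ of $\delta_v-2$ convergent power series whose monomials have $\omega_v$-weight at least 1. There are $|W|-2$ series in all. Let $f_v$ be the part of $F_v$ of weight exactly 1.

For nodes $x\ne v$, let $f_x^{\to v}$ be obtained from $f_x$ by setting to zero all variables in the direction of $v$ from $x$. By Lemma 2.1(c), there is a constant $c>0$ such that
$$F_x=f_x^{\to v}+(\text{terms of $\omega_v$-weight}>c),\qquad f_x^{\to v}\text{ is homogeneous of $\omega_v$-weight }c.\tag{3.1}$$

Following [NW, §3], define $C_{ve}\subset\mathbb C^{W_{ve}}$ by the $|W_{ve}|-1$ equations $f_x^{\to v}=0$, where $x$ runs over the nodes of $\Delta_{ve}$. If $e$ ends in a leaf, then $C_{ve}=\mathbb C$. The set $C_{ve}$ is invariant under the $\mathbb C^*$-action with weights $a_{ve}$, which we write $\lambda\cdot p$.

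Call $C_{ve}$ *regular* if at each of its nonzero points all coordinates are nonzero and its equations have independent differentials. In that case $C_{ve}\setminus0$ is a finite union of free orbits, which are its connected components. Let $P_{ve}$ be the set of these orbits.

Given nonzero points $p_e\in C_{ve}$ for all $e$ at $v$, put
$$\varphi(t)=f_v\big((t_e\cdot p_e)_e\big),\qquad t\in\mathbb C^{\delta_v}.\tag{3.2}$$
This is a tuple of $\delta_v-2$ polynomials of degree 1 for the weights $1/b_{ve}$. Call any such tuple *good* if:

- **(G1)** its components have independent differentials at every nonzero solution of $\varphi=0$;
- **(G2)** for each inner edge $e$, every nonzero solution of $\varphi=t_e=0$ has $t_f\neq0$ for all $f\ne e$, and the components of $\varphi|_{t_e=0}$ have independent differentials there.

The system is **nondegenerate** if all the tuples (3.2) are good. Moving $p_e$ within its orbit only rescales $t_e$.

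A *Brieskorn tuple* is $\varphi_i=\sum_ec_{ie}t_e^{b_{ve}}$, with all maximal minors of $(c_{ie})$ nonzero. At most one coordinate vanishes at a nonzero solution, so Brieskorn tuples are good.

**Lemma 3.1.** *Let $\varphi$ be good, and let $\mathbb C^*$ act on $B=\{\varphi=0\}\setminus0$ with weights $L_v/b_{ve}$. Then $B/\mathbb C^*$ is a smooth connected curve of genus $\gamma_v$.*

*There are disjoint sets $O_e$ of orbits, with $|O_e|=n_{ve}$, such that an orbit in $O_e$ has stabilizer of order $L_v/L_{ve}$, acting on the normal line by $\lambda^{L_v/b_{ve}}$. All other orbits are free. If $e$ is inner, or if $\varphi$ is a Brieskorn tuple, one can take $O_e$ to be the set of orbits with $t_e=0$.*

*Proof.* For a Brieskorn tuple, $t\mapsto[t_e^{b_{ve}}]_e$ maps $B/\mathbb C^*$ onto a projective line, with degree $\prod_e b_{ve}/L_v$. It is branched only where some $t_e=0$, and there are $n_{ve}$ orbits with $t_e=0$. The surface $B$ is connected, since a two-dimensional isolated complete intersection singularity is normal. Riemann–Hurwitz gives (2.1), and the stabilizers are read off from the weights.

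Good tuples form a Zariski open subset of a vector space, because weighted projective space is complete. This subset is therefore connected. Over it, the intersections of $B$ with the unit sphere form a proper smooth family of $S^1$-manifolds. By (G2), the loci $t_e=0$ for inner $e$ form disjoint smooth subfamilies. The equivariant Ehresmann theorem transports the assertions from a Brieskorn tuple to $\varphi$. ∎

**Lemma 3.2.** *Let $e=uv$ be inner. Suppose that $C_{vf}$ is regular for all $f\neq e$, and that (G2) holds at $v$ for the edge $e$. Then $C_{ue}$ is regular.*

*Consequently, for a nondegenerate system all $C_{ve}$ are regular, and projection defines maps*
$$\rho_{ue}:P_{ue}\to\prod_{f\ne e}P_{vf}$$
*all of whose fibres have $n_{ve}$ elements.*

*Proof.* The set $C_{ue}$ is cut out in $\prod_{f\ne e}C_{vf}$ by $f_v^{\to u}=0$. Write a nonzero point as $(t_f\cdot p_f)$ with all $p_f\ne0$. Then $(t_f)$ is a nonzero solution of $\varphi|_{t_e=0}=0$. By (G2) every $t_f$ is nonzero. So the $t_f$ are local coordinates on the product, and (G2) gives regularity.

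Induction on the size of $\Delta_{ue}$ now shows that all these curves are regular for a nondegenerate system. By Lemma 2.1(a), a fibre of $\rho_{ue}$ is the set of orbits in $B\cap\{t_e=0\}$. Lemma 3.1 counts these. ∎

**Proposition 3.3.** *Splice diagram equations are nondegenerate. A nondegenerate system exists if and only if the weak semigroup condition holds.*

*Proof.* If $C_{ve}$ is regular, then $M_{ve}(t_e\cdot p_e)$ is a nonzero multiple of $t_e^{b_{ve}}$. Condition (G2) for $e$ involves only the $p_f$ with $f\ne e$. Hence, for splice diagram equations, induction with Lemma 3.2 shows that every $C_{ve}$ is regular. Every tuple (3.2) is then a Brieskorn tuple.

Now assume the weak condition. Use splice diagram equations at the nodes where they exist. Any other node $v$ has one inner edge $e$ and leaf variables $x_0,\dots,x_k$, with edge weights $r_0,\dots,r_k$. After renumbering, there is for each $i\geq1$ a monomial $M_i$ of $\omega_v$-weight $1-1/r_i$ in the variables of $W_{ve}$. At $v$ take the equations
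$$x_i^{r_i}+c_ix_iM_i=x_0^{r_0},\qquad 1\le i\le k,$$
with $c_i=0$ exactly when $r_i=1$.

The terms $c_ix_iM_i$ do not occur in any $f_v^{\to u}$. Thus (G2) holds at $v$. The same induction shows that all the curves $C_{xf}$ are regular, and they do not depend on the $c_i$. It remains to arrange (G1) at $v$ where $t_e\neq0$, and we may normalize $t_e=1$.

The equations become $h_i(t_i)=t_0^{r_0}$, where $h_i(t)=t^{r_i}+c_iM_i(p_e)t$. If $r_i=1$, then $h_i$ has no critical point. Otherwise its critical values have absolute value
$$(r_i-1)\,|c_iM_i(p_e)/r_i|^{r_i/(r_i-1)}\ne0 .$$
Only finitely many $p_e$ need be considered, so we can choose the $c_i$ such that no two $h_i$ share a critical value. Then at a solution at most one $h_i'(t_i)$ vanishes, and if one does, $t_0\ne0$. The Jacobian therefore has rank $k$.

Conversely, suppose a nondegenerate system exists and $d_v\notin H_{ve}$. Then $\varphi$ contains no pure power of $t_e$, so it vanishes on the $t_e$-axis. By (G2), no other edge at $v$ is inner. By (G1) on this axis, $\varphi$ contains monomials $t_ft_e^{j}$, $j\ge0$, for at least $\delta_v-2$ different edges $f=vw$. For these leaves, $d_v-\ell_{vw}\in H_{ve}$. ∎

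## 4. Models

We now describe a structure shared by the two singularities we wish to compare.

A **$\Delta$-model** of a normal surface germ $X$ consists of:

- a proper modification $\overline X\to X$, with $\overline X$ normal, which is an isomorphism over $X\setminus0$;
- finite sets $P_{ve}$, with one element when $e$ ends in a leaf;
- for each inner edge $e=uv$, in both directions, a map $\rho_{ue}:P_{ue}\to\prod_{f\ne e}P_{vf}$ whose fibres all have $n_{ve}$ elements.

These must satisfy three conditions.

**(M1)** The exceptional curves are indexed as $\Theta(v,\mathbf p)$, with $v$ a node and $\mathbf p\in\prod_eP_{ve}$. Such a curve *of type $v$* is smooth of genus $\gamma_v$.

**(M2)** The surface $\overline X$ and its exceptional divisor are smooth outside the following distinct *marked points*.

- For inner $e=uv$, there is one point of type $e$ for each $(p,p')\in P_{ve}\times P_{ue}$. There $\Theta(v,(p,\rho_{ue}p'))$ meets $\Theta(u,(p',\rho_{ve}p))$.
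- For $e=vw$ ending in a leaf, there are $n_{ve}$ points of type $e$ on each curve of type $v$.

At a point of type $e$, the germ of $\overline X$ is $S_e$, with a curve of type $v$ corresponding to the ray of $\omega_v$. For $e=vw$, we call the curve germ corresponding to $\varepsilon_w$ an *arrow labelled $w$*.

**(M3)** If the leaf $w$ is not adjacent to $v$, the divisor $\sum_{x,\mathbf q}m_{x,w}\Theta(x,\mathbf q)$ has intersection number zero with every curve of type $v$.

**Proposition 4.1.** *The dual graph of a $\Delta$-model is the graph in Theorem B. Two germs with $\Delta$-models have orientation-preservingly diffeomorphic links, compatibly with the labelled arrows.*

*Proof.* Number each fibre of each $\rho_{ue}$ arbitrarily. This identifies $P_{ue}$ with $\{1,\dots,n_{ve}\}\times\prod_{f\ne e}P_{vf}$. By induction on the size of $\Delta_{ue}$ we obtain bijections
$$P_{ue}\cong\prod_{x\text{ a node of }\Delta_{ue}}\{1,\dots,n(x,u)\},$$
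under which $\rho_{ue}$ deletes the coordinate of $v$. No compatibility condition arises, because each $P_{ue}$ is the source of only one map. Now (M1) and (M2) give the stated graph.

At a point of inner type $e=uv$, the two curves have intersection number $1/[N_e:\mathbb Zm_u+\mathbb Zm_v]$. Choose a leaf $w$ not adjacent to $v$. By (M3), a curve $\Theta$ of type $v$ has
$$\Theta^2=-\sum_{e=uv\text{ inner}}\frac{n_{ve}\,m_{u,w}}{m_{v,w}\,[N_e:\mathbb Zm_u+\mathbb Zm_v]}.\tag{4.1}$$

Resolve the marked points using a fixed regular subdivision of each $\tau_e$. The new chains, the corrections to (4.1), and the positions of the arrows depend only on these subdivisions. So both germs have the same good resolution graph, including genera and arrows. Plumbing recovers the oriented link and the links of the arrows from this graph [N1]. ∎

## 5. The model of a nondegenerate system

**Proposition 5.1.** *A nondegenerate system defines a complete intersection surface germ $X$, smooth outside $0$, which has a $\Delta$-model. For splice diagram equations, the strict transform of $z_w=0$ is the union of the arrows labelled $w$.*

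*Proof.* **Step 1: a toric modification.** For each node $v$, take the star subdivision of the positive orthant at $\omega_v$. Its cones are generated by a proper subset of the $\varepsilon_w$, with or without $\omega_v$. Let $\mathcal F$ be the common refinement of these fans. The resulting toric morphism $Z\to\mathbb C^W$ is proper and is an isomorphism away from the origin. Let $\overline X$ be the closure of $X\setminus0$ in $Z$, over a small ball.

Let $I_v$ be the set of leaves adjacent to $v$, and put
$$\sigma_v=\langle\omega_v,\ \varepsilon_w:w\in I_v\rangle,\qquad \kappa_{ve}=\langle\omega_v,\ \varepsilon_w:w\in W_{ve}\rangle .$$
For inner $e=uv$ we have
$$\kappa_{ve}\cap \kappa_{ue}=\tau_e.\tag{5.1}$$
Indeed, a vector in the intersection is proportional to $a_{ue}$ on $W_{ue}$ and to $a_{ve}$ on $W_{ve}$. It is therefore a linear combination of $\omega_v$ and $\omega_u$. By Lemma 2.1(b), such a combination lies in both cones exactly when both coefficients are nonnegative.

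By Lemma 2.1(c), each of $\sigma_v$ and $\tau_e$ lies in a cone of every star subdivision. Since $\sigma_v$ is itself a cone of one of them, and by (5.1), both belong to $\mathcal F$. Let $U_v,U_e\subset Z$ be their affine charts.

**Step 2: the chart at a node.** Put $V=\mathbb C^{I_v}\times(\mathbb C^*)^{W\setminus I_v}$. Then $U_v=(\mathbb C\times V)/\mathbb C^*$, where
$$\lambda(s,y)=\big(\lambda^{-1}s,(\lambda^{m_{v,w}}y_w)\big),\qquad z_w=s^{m_{v,w}}y_w .$$
Pull back each equation and divide by the largest possible power of $s$. By (3.1), at $s=0$ we obtain the equations of all the $C_{ve}$, together with $f_v=0$.

Their zero set in $V$ is a disjoint union indexed by $\mathbf p\in\prod_eP_{ve}$. The piece indexed by $\mathbf p$ is
$$B^\circ=\{\varphi=0,\ t_e\ne0\text{ for all inner }e\},$$
with $\varphi$ as in (3.2). By regularity and (G1), the equations have independent differentials there. So near $s=0$ the divided equations define a smooth threefold transverse to $s=0$, whose quotient is $\overline X$. Let $\Theta(v,\mathbf p)$ be the closure of $B^\circ/\mathbb C^*$.

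At free orbits the quotient is smooth. Consider an orbit in $O_e$, with $e=vw$ ending in a leaf, and put $k=L_v/L_{ve}$ and $q=L_v/b_{ve}$. By Lemma 3.1, the quotient there is $\mathbb C^2/(\mathbb Z/k)$ with weights $(-1,q)$. This is $S_e$, because $N_e$ has the basis $\varepsilon_w,\ (m_v-q\varepsilon_w)/k$. For a Brieskorn tuple we may use $s,y_w$ as the coordinates on this $\mathbb C^2$, so the arrow is the strict transform of $z_w=0$.

**Step 3: the chart at an inner edge $e=uv$.** Choose subtori $T\subset(\mathbb C^*)^{W_{ve}}$ and $T'\subset(\mathbb C^*)^{W_{ue}}$ complementary to the one-parameter subgroups $a_{ve}$ and $a_{ue}$. Then
$$U_e=S_e\times T\times T',\qquad z=(\lambda\cdot y,\ \lambda'\cdot y'),$$
where $\lambda,\lambda'$ are coordinates on the torus of $S_e$. Let $o$ be the torus-fixed point of $S_e$.

Let $x$ be a node of $\Delta_{ve}$, and let $k_x$ be the $a_{ve}$-degree of $f_x^{\to v}$. Among the monomials of $F_x$, those of $f_x^{\to v}$ minimize both the $\omega_u$-weight and the $\omega_v$-weight, and no others minimize both. This follows from (3.1) and, when $x=u$, from the definition of a system. Hence $\lambda^{-k_x}F_x$ is holomorphic near $\{o\}\times T\times T'$ and restricts there to $f_x^{\to v}(y)$. The same holds on the other side of $e$.

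The solutions of the restricted equations are indexed by $P_{ve}\times P_{ue}$. By regularity, the Jacobian in $(y,y')$ is invertible at each of them. By the implicit function theorem, $\overline X$ is locally the graph of a holomorphic map $(S_e,o)\to T\times T'$.

Near the point $(p,p')$, the exceptional branch belonging to $\omega_v$ has its $W_{ve}$-coordinates on the orbit $p$. For $f\neq e$, its $W_{vf}$-coordinates lie on the projection of $p'$. This follows by continuity, because the orbits in each $P_{vf}$ are finitely many disjoint closed subsets of the torus. So this branch lies on $\Theta(v,(p,\rho_{ue}p'))$. The statement for $u$ is symmetric.

**Step 4: there are no other exceptional points.** By curve selection, any point of $\overline X$ over $0$ is the limit of a holomorphic arc $z(s)$ lying in $X\setminus0$ for $s\ne0$. Let $\alpha_w\in\mathbb Z_{>0}\cup\{\infty\}$ be the order of $z_w(s)$. After reparametrizing, we may assume that $c_v=\min_w\alpha_w/m_{v,w}$ is an integer for every node $v$. Put
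$$\zeta^v=\lim_{s\to0}\big(s^{-c_vm_{v,w}}z_w(s)\big)_w\neq0 .$$
By (3.1), $\zeta^v=(t_e\cdot p_e)_e$ for some nonzero points $p_e\in C_{ve}$ and some nonzero solution $t$ of $\varphi=0$.

If $\zeta^v\in V$ for some $v$, the arc converges in $U_v$. Otherwise every node $v$ has an inner edge $e(v)$ with $t_{e(v)}=0$. By (G2) and regularity, all coordinates of $\zeta^v$ outside $W_{v\,e(v)}$ are then nonzero.

There are more nodes than inner edges, so $e(u)=e(v)=e$ for some edge $e=uv$. Thus $\alpha\ge c_vm_v$ with equality outside $W_{ve}$, and $\alpha\ge c_um_u$ with equality outside $W_{ue}$. So $\alpha$ is finite and lies in $\kappa_{ve}\cap\kappa_{ue}=\tau_e$. The arc therefore converges in $U_e$. Points of $U_e$ outside its closed orbit lie in $U_u\cup U_v$, so Steps 2 and 3 cover every case.

**Step 5: conclusion.** By properness, the local descriptions above cover the preimage of a neighbourhood of $0$. They show that the $|W|-2$ equations have independent differentials on $X\setminus0$. Thus $X$ is a complete intersection surface, smooth outside $0$, and hence normal.

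Steps 2 and 3, with Lemmas 3.1 and 3.2, give (M1) and (M2). If $w\notin I_v$, the same charts show that near a curve of type $v$ the divisor in (M3) is the divisor of $z_w$. This proves (M3). ∎

## 6. The model of the universal abelian cover

Let $Y$ be a normal surface singularity with good resolution graph $\Gamma$. One exists by Grauert's criterion. No semigroup condition is assumed in this section. Choose a small curve $C_w$ transverse to each leaf curve $E_w$ at a general point.

**Proposition 6.1.** *The universal abelian cover $X'$ of $Y$ has a $\Delta$-model whose arrows labelled $w$ form the preimage of $C_w$.*

*Proof.* The group $D$ is generated by the meridians $\mu_j$ of the curves $E_j$, with relations $\sum_jA_{ij}\mu_j=0$. Let $\nu_j\in\mathbb Q^W$ be the $j$-th row of $-A^{-1}$, restricted to the leaves. Setting $\varepsilon_i=0$ for $i\notin W$, we have
$$\sum_jA_{ij}\nu_j+\varepsilon_i=0.\tag{6.1}$$
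We use two facts from [NW].

- The map $\mu_j\mapsto\nu_j$ embeds $D$ in $\mathbb Q^W/\mathbb Z^W$ (Proposition 5.2).
- For any negative definite tree, $\det\Gamma\cdot(-A^{-1})_{ij}$ is the product of the determinants of the components left after deleting the path from $i$ to $j$ (Theorem 12.2).

In particular, $\nu_v=(d_v/\det\Gamma)\,\omega_v$ for a node $v$.

**Step 1: lattices.** Let $j=j(e)$ be the neighbour of $v$ in $\Gamma_{ve}$. Let $(\xi_i)$ be the $j$-th row of $-A(\Gamma_{ve})^{-1}$. By the second fact, $\xi_w=\ell'_{vw}/d_{ve}$ for $w\in W_{ve}$. Solving the equations (6.1) with $i\in\Gamma_{ve}$ gives
$$\nu_j=\xi_j\nu_v+a_{ve}/b_{ve}.$$

Root $\Gamma_{ve}$ at $j$. The numbers $b_{ve}\xi_i$ are integers at the leaves $w\in W_{ve}$. For $i\ne j$, the relation $\sum_{i'}A_{ii'}\xi_{i'}=0$ expresses the value at the parent of $i$ as an integral combination of the values at $i$ and its children. Working inwards gives $b_{ve}\xi_j\in\mathbb Z$. Hence
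$$a_{ve}\equiv b_{ve}\,\nu_{j(e)}\pmod{\mathbb Z\nu_v}.\tag{6.2}$$

Let $\Lambda_v$ be the lattice generated by $\nu_v$ and all the $\nu_{j(e)}$. By (6.2) it contains $N_v$, which has rank $\delta_v$. So all relations among its generators are multiples of (6.1) at $v$. It follows that $\Lambda_e=\mathbb Z\nu_v\oplus\mathbb Z\nu_{j(e)}$ is a direct summand of $\Lambda_v$. It spans the plane of $\tau_e$. Since $N_v$ is saturated in $\mathbb Z^W$, we obtain
$$\Lambda_v\cap\mathbb Z^W=N_v,\qquad\Lambda_e\cap\mathbb Z^W=N_e.\tag{6.3}$$
Let $D_v,D_e\subset D$ be the images of $\Lambda_v,\Lambda_e$.

**Step 2: local structure.** Contract all exceptional curves other than the nodes, obtaining $\overline Y$. Each edge $e$ at $v$ gives a point $y_e$ where $E_v$ meets another node curve $E_u$ or a curve $C_w$.

By the Hirzebruch–Jung description, the germ at $y_e$ with these two curves is toric. Along the contracted chain, (6.1) is exactly the recurrence for the primitive ray generators. So the germ has lattice $\Lambda_e$ and cone $\tau_e$. The lattice $\Lambda_e$ is the local fundamental group of the complement of the two curves, and the monodromy of the cover is reduction modulo $\mathbb Z^W$.

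Let $\overline X'$ be the normalization of $\overline Y$ in $X'$. By (6.3), its germ at every point over $y_e$ is $S_e$. Elsewhere it is smooth, with smooth exceptional divisor. The points over $y_e$ correspond to $D/D_e$, the curves over $E_v$ correspond to $D/D_v$, and incidence is the quotient map.

By (6.2) and (6.3), a curve over $E_v$ is a Galois cover of $E_v$ with group
$$D_v/\langle\mu_v\rangle=\Lambda_v/(N_v+\mathbb Z\nu_v)\cong\Big(\bigoplus_e\mathbb Z/b_{ve}\Big)\Big/\langle(1,\dots,1)\rangle .$$
The monodromy at $y_e$ is the $e$-th generator. This group has order $\prod_e b_{ve}/L_v$, and its quotient by the $e$-th generator has order $n_{ve}$. So the curve has $|D_v/D_e|=n_{ve}$ points over $y_e$, and its genus is $\gamma_v$.

**Step 3: incidence.** Put $P_{ve}=D(\Gamma_{ve})/\langle\mu_{j(e)}\rangle$. If $e$ ends in a leaf, the relations along the chain show that this group is trivial.

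Killing $\mu_v$ and the meridians of its neighbours splits the presentation of $D$ into one block for each branch. For inner $e=uv$, killing $D_e$ kills the meridians on the chain from $v$ to $u$, endpoints included, and leaves one block on each side. Thus
$$D/D_v=\bigoplus_fP_{vf},\qquad D/D_e=P_{ve}\oplus P_{ue}.$$
The quotient map $D/D_e\to D/D_v$ is the identity on $P_{ve}$. On $P_{ue}$ it is a surjective homomorphism $\rho_{ue}:P_{ue}\to\bigoplus_{f\ne e}P_{vf}$, whose kernel has order $|D_v/D_e|=n_{ve}$. This proves (M1) and (M2).

**Step 4: multiplicities.** By (6.1), the $\mathbb Q$-divisor $C_w+\sum_j\nu_{j,w}E_j$ has degree zero on every exceptional curve. Push it down to $\overline Y$ and pull it back to $\overline X'$.

The ramification index over a node curve $E_x$ is the order $r$ of $\nu_x$ modulo $\mathbb Z^W$. Since $\nu_x$ is primitive in $\Lambda_x$ and $m_x\in\Lambda_x$, we have $r\nu_x=m_x$. So the exceptional part of the pullback is the divisor in (M3). If $w\notin I_v$, the remaining part misses the curves of type $v$. This proves (M3). ∎

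**Proof of Theorems A and B.** By Propositions 5.1 and 6.1, both $X$ and $X'$ have $\Delta$-models. Proposition 4.1 gives the dual graph and identifies their links, together with the arrows. The remaining assertions are Proposition 3.3. ∎

**Example 6.2.** Let $\Gamma$ have two adjacent nodes: one of weight $-5$ with leaves $-2,-3$, and one of weight $-1$ with leaves $-2,-5$. Then $\det\Gamma=15$ and $\Delta=(2,3,3;2,5,25)$. At the first node, $d_v=18$ and $H_{ve}=\langle12,30\rangle$, so the semigroup condition fails. The weak condition holds, because $18-6=12$. By Theorem A, the link of
$$x^3+xz=y^2,\qquad u^2+z^5+x^{11}y=0$$
is the universal abelian cover of $\Sigma(\Gamma)$.

## 7. Proof of Theorem C

The construction is modelled on the double cover of a quotient-cusp by a cusp [NW03].

Let $j$ be the attaching vertex of $\Gamma_0$, and put $r=\det\Gamma_0$ and $r'=\det(\Gamma_0\setminus j)$. Expansion gives
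$$\det\Gamma=4\big((\beta-1)r-r'\big),\qquad\det\Gamma^\sharp=2r\big((\beta-1)r-r'\big).$$
So $\beta\geq2$, and $\Gamma^\sharp$ is negative definite and minimal. Call its middle vertex $0$, and denote its left–right symmetry by a bar.

**The group and the equations.** Use coordinates $(z,z')$ for the leaves of the two copies of $\Gamma_0$. The group $D^\sharp=D(\Gamma^\sharp)$ acts diagonally, with $\mu_i$ acting as $\exp(2\pi\sqrt{-1}\,\nu_i)$. Write $\nu_0=(\alpha,\alpha)$, and put
$$h=\operatorname{diag}\exp(\pi\sqrt{-1}\,\alpha),\qquad\sigma(z,z')=(hz',hz).$$
Then $\sigma^2=\mu_0$, and $\sigma g\sigma^{-1}=\bar g$ for $g\in D^\sharp$. So $G=\langle D^\sharp,\sigma\rangle$ has order $2\det\Gamma^\sharp=r\det\Gamma$.

Choose equivariant splice diagram equations $F$ at the nodes of the first copy, and use $F\circ\sigma$ at the nodes of the second. Together these are equivariant splice diagram equations for $\Gamma^\sharp$, and their zero set $X$ is $G$-invariant. By [NW, Theorem 7.2], $D^\sharp$ acts freely on $X\setminus0$, and $X/D^\sharp$ has graph $\Gamma^\sharp$.

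**The action is free.** For $g\in D^\sharp$, the element $(\sigma g)^2\in D^\sharp$ is $\mu_0+g+\bar g$ in additive notation. Suppose it vanishes. Lift $g$ to an integer vector $\xi$ indexed by the vertices. Then $\mathbf e_0+\xi+\bar\xi=A(\Gamma^\sharp)\eta$ for some integer vector $\eta$. The matrix is nonsingular, so $\eta=\bar\eta$. The coordinate at the vertex $0$ reads
$$1+2\xi_0=-(2\beta-2)\eta_0+2\eta_j,$$
which is impossible by parity. Hence $(\sigma g)^2$, and therefore $\sigma g$, has no fixed point on $X\setminus0$.

**The quotient.** The map $\sigma$ induces an involution of the minimal good resolution of $X/D^\sharp$. It exchanges the curves $z_w=0$ and $z'_w=0$, so it exchanges the two copies of $\Gamma_0$. Its only fixed points are therefore two points of $E_0$.

The quotient has two $A_1$ points on the image of $E_0$, and that image has self-intersection $-(\beta-1)$. Resolving them gives a $(-\beta)$-curve with two $(-2)$-leaves. Thus $X/G$ has graph $\Gamma$.

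If $r=1$, then $D^\sharp/\langle\mu_0\rangle$ is a quotient of $D(\Gamma_0)^2=0$. So $G=\langle\sigma\rangle$ is cyclic of order $\det\Gamma$, and the cover is the universal abelian one.

**The diagrams $(2,2,1;p,q,s)$.** Here $r=1$ and $p,q\geq2$. Also $\gcd(p,q)=1$, because $g_{ve}$ divides $d_{ve}=1$. The weak semigroup condition fails, since neither $4$ nor $2$ lies in $\langle4p,4q\rangle$.

The diagram of $\Gamma^\sharp$ is $(p,q,s';p,q,s')$ for some $s'$. Blowing up a general point of $E_0$ makes $0$ a node with weights $1,1,1$, and changes neither $s'$ nor the determinant. Every edge determinant is a positive multiple of the determinant of the graph [NW, Proposition 12.3]. Hence $s'-pq$ is a positive multiple of $\det\Gamma^\sharp$.

In particular $s'=iq+kp$ for some integers $i,k\ge0$, which is the semigroup condition. The generator $\mu_0$ of $D^\sharp$ acts on $(x,y,x',y')$ with weights $(q,p,q,p)$ modulo $\det\Gamma^\sharp$. So $x^p$, $y^q$ and $x'^iy'^k$ have the same character, which is the congruence condition. ∎

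For an infinite family, let $\Gamma_0$ be the chain $-2,-1,-3$, attached at its middle vertex, and let $\beta=n+7$ with $n\ge1$. The universal abelian cover is
$$x^2+y^3+y'^{\,n+3}=x'^2+y'^3-y^{n+3}=0.$$
Its covering group is generated by $(x,y,x',y')\mapsto(\zeta^3x',\zeta^2y',\zeta^3x,\zeta^2y)$, where $\zeta=\exp(2\pi\sqrt{-1}/4n)$.

## 8. Proof of Theorem D

Suppose an isolated complete intersection singularity $Y$, with maximal ideal $\mathfrak m$, has this link. We show that its embedding dimension is too large for its multiplicity.

By [N1], its minimal good resolution has two adjacent nodes of weights $-7$ and $-1$, each with leaves $-2$ and $-3$. Blow down three times. What remains is a rational curve $C$ with one ordinary cusp and $C^2=-1$, together with disjoint curves $E_2,E_3$ of self-intersections $-2,-3$. These meet $C$ transversally at distinct smooth points $Q,R$. For $n\geq1$ put
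$$Z_n=nC+\lceil n/2\rceil E_2+\lceil n/3\rceil E_3,\qquad I_n=H^0(\mathcal O(-Z_n)),\qquad\mathcal L_n=\mathcal O_C(-Z_n).$$
Then $I_1=\mathfrak m$ and $I_aI_b\subset I_{a+b}$. The degrees $n-\lceil n/2\rceil-\lceil n/3\rceil$ of the $\mathcal L_n$ are:

| $n$ | 1 | 2–5 | 6 | 7 | 8–11 | 12 | $\ge13$ |
|---|---|---|---|---|---|---|---|
| $\deg\mathcal L_n$ | $-1$ | 0 | 1 | 0 | 1 | 2 | $\ge1$ |

One passes from $Z_n+C$ to $Z_{n+1}$ by adding $E_2$ if $2\mid n$, and $E_3$ if $3\mid n$. On each added curve, $\mathcal O(-Z_n-C)$ has degree $-1$, so the cohomology does not change. Hence there are exact sequences
$$0\to I_n/I_{n+1}\to H^0(\mathcal L_n)\to H^1(\mathcal O(-Z_{n+1}))\to H^1(\mathcal O(-Z_n))\to H^1(\mathcal L_n).$$

Since $Y$ is Gorenstein, adjunction shows that $-Z_8$ is a canonical divisor. The divisor $-Z_6$ is nef on the exceptional curves, and $Z_{8+6k}=Z_8+kZ_6$. So Grauert–Riemenschneider vanishing gives $H^1(\mathcal O(-Z_{8+6k}))=0$ for all $k\geq0$. Since $C$ has arithmetic genus one, $H^1(\mathcal L_n)=0$ for $n\ge8$. Descending induction gives $H^1(\mathcal O(-Z_n))=0$ for all $n\ge8$. Therefore
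$$I_n/I_{n+1}\cong H^0(\mathcal L_n)\qquad(n\ge7).\tag{8.1}$$

**Embedding dimension.** By adjunction, $\mathcal L_7\cong\omega_C\cong\mathcal O_C$. The group $\operatorname{Pic}^0C$ is the additive group $\mathbb C$, and distinct smooth points have distinct classes. So we may identify $\operatorname{Pic}C$ with $\mathbb Z\oplus\mathbb C$ in such a way that $Q=(1,0)$ and $R=(1,7)$.

Triviality of $\mathcal L_7$ forces $\mathcal O_C(-C)=(1,3)$. Then $\mathcal L_2,\dots,\mathcal L_5$ are $(0,-1)$, $(0,2)$, $(0,-2)$, $(0,1)$. None of these has a section, and neither does $\mathcal L_1$. Hence $\mathfrak m=I_6$.

Let $\epsilon=\dim I_6/I_7\in\{0,1\}$. By (8.1), $\dim I_7/I_{13}=7$, so $\dim\mathfrak m/I_{13}=7+\epsilon$. The image of $\mathfrak m^2$ in this space has dimension at most $\epsilon$. Thus the embedding dimension is at least 7. A complete intersection surface of embedding dimension at least 7 is cut out by at least five equations of order at least 2. So its multiplicity is at least $32$.

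**Multiplicity.** The bundle $\mathcal L_{12}$ has degree 2, so it is generated by two general sections. By (8.1) they lift to $f,g\in I_{12}$. Since $Z_{12}\cdot E_2=Z_{12}\cdot E_3=0$, the lifts generate $\mathcal O(-Z_{12})$ along the whole exceptional divisor. Therefore the multiplicity of $Y$ is at most
$$e\big((f,g)\big)=-Z_{12}^2=24 .$$
This contradicts the lower bound $32$. ∎

## References

[CPS] M. A. Cueto, P. Popescu-Pampu, D. Stepanov, *Local tropicalizations of splice type surface singularities*, Math. Ann., doi:10.1007/s00208-023-02755-y; arXiv:2108.05912.

[N1] W. D. Neumann, *A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves*, Trans. Amer. Math. Soc. 268 (1981).

[N2] W. D. Neumann, *Abelian covers of quasihomogeneous surface singularities*, Proc. Sympos. Pure Math. 40, Part 2 (1983).

[NW] W. D. Neumann, J. Wahl, *Complete intersection singularities of splice type as universal abelian covers*, Geom. Topol. 9 (2005), 699–755.

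[NW02] W. D. Neumann, J. Wahl, *Universal abelian covers of surface singularities*, in Trends in Singularities, Birkhäuser (2002); arXiv:math/0110167.

[NW03] W. D. Neumann, J. Wahl, *Universal abelian covers of quotient-cusps*, Math. Ann. 326 (2003).

[NW10] W. D. Neumann, J. Wahl, *The end curve theorem for normal complex surface singularities*, J. Eur. Math. Soc. 12 (2010), 471–503.

[O] T. Okuma, *Universal abelian covers of certain surface singularities*, Math. Ann. 334 (2006); arXiv:math/0503733.

[P1] H. M. Pedersen, *Splice diagram determining singularity links and universal abelian covers*, Geom. Dedicata 150 (2011); arXiv:0811.2213.

[P2] H. M. Pedersen, *Constructing universal abelian covers of graph manifolds*, arXiv:1011.0555.

[P3] H. M. Pedersen, *Splice diagram singularities and the universal abelian cover of graph orbifolds*, arXiv:1011.0890.

[W] J. Wahl, *Splice diagrams and splice-quotient surface singularities*, Celebratio Mathematica; arXiv:2202.00587.
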